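# Sharp tail asymptotics for the size of the vacant set on the three-dimensional discrete torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finitely many independent random walks run on the torus $\mathbb Z_n^3$ for a time proportional to $n^3$. The number of vertices they leave unvisited has standard deviation of order $n^2$. We determine the logarithmic asymptotics of both its tails, with exact constants, for all deviations $n^2\ll x\ll n^3$. An excess $x$ has probability $\exp(-(c_++o(1))x/n^2)$, whereas a deficit $x$ has probability $\exp(-(c_-+o(1))x^3/n^6)$. The cubic law comes from a term of order $\lambda^{3/2}$ in the free energy, of the kind known from the theory of screening. The proof reveals the trajectory along dyadic time scales, shows that the resulting martingale bounds its own quadratic variation, and compares what remains with a Gaussian field.

## 1. Introduction

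Let $\ell\ge1$ independent $\frac12$-lazy random walks move on $\mathbb Z_n^3$ from independent uniform starting points. Let $V=V_n^{(\ell)}(t)$ be the number of vertices that none of them has visited by time $t$. Throughout, $\ell$ is fixed and $t/n^3\to u\in(0,\infty)$. Write $g=G(0)$ for the expected number of visits to the origin by the lazy walk on $\mathbb Z^3$ started there, and put
$$\beta:=\frac{24\,\ell u}{g^2}\,e^{-\ell u/g}.$$
The mean of $V$ is asymptotic to $n^3e^{-\ell u/g}$. Dey and Kim [11, Theorem 1.3] proved that
$$\operatorname{Var}(V)\sim\frac{\beta^2n^4}{32\pi^4}\sum_{v\in\mathbb Z^3\setminus\{0\}}|v|^{-4}.$$
They asked about the distribution of $V$, and for a probabilistic account of how its fluctuations arise. Our first main result gives both tails of this distribution at every scale between the standard deviation and the mean.

**Theorem 1.1.** *If $n^2\ll x\ll n^3$, then*
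$$\log\mathbb P(V\le \mathbb EV-x)\sim-\frac{64\pi^2}{3\beta^3}\cdot\frac{x^3}{n^6},\tag{1.1}$$
$$\log\mathbb P(V\ge \mathbb EV+x)\sim-\frac{4\pi^2}{\beta}\cdot\frac{x}{n^2}.\tag{1.2}$$

Neither tail is Gaussian anywhere in this range. The cubic law (1.1) is the harder half. It follows from the asymptotics of the free energy of walks that are rewarded for each vertex they visit.

**Theorem 1.2.** *If $n^{-2}\ll\lambda\ll1$, then*
$$\log\mathbb E\,e^{-\lambda(V-\mathbb EV)}\sim\frac{(\beta\lambda)^{3/2}}{12\pi}\,n^3 .$$

The cubic bound persists up to deviations of the order of the volume.

**Theorem 1.3.** *There are $c,C>0$ such that $\mathbb P(V\le\mathbb EV-x)\le C\exp(-cx^3/n^6)$ for all large $n$ and all $x\ge0$. Moreover,*
$$\lim_{\theta\downarrow0}\limsup_{n\to\infty}\left|\frac{\log\mathbb P(V\le\mathbb EV-\theta n^3)}{\theta^3n^3}+\frac{64\pi^2}{3\beta^3}\right|=0 .$$

**Remark 1.4.** The following heuristic explains the results and is not used in the proofs. If the local time near a vertex is about $L$, the vertex is vacant with probability about $e^{-L/g}$. The total local time is fixed, so the linear term in the expansion of this function does not contribute to $V$. On large scales the local time fluctuates like a Gaussian free field. This suggests
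$$V-\mathbb EV\approx\frac12\sum_{k\ne0}\frac{\beta}{|k|^2}\bigl(|Z_k|^2-1\bigr),$$
where $Z_k$ are the normalized Fourier modes of the field. An excess is obtained by inflating the lowest mode. A deficit $x$ requires damping all modes with $|k|\lesssim x/n^3$, and their number is of order $x^3/n^6$.

Making this rigorous requires control of the error on events of probability nearly as small as $e^{-cn^3}$. The first step is Proposition 3.1. Under any change of measure, it compares $V$ with a convex function of the conditional hitting probabilities given a skeleton of the walk. The error is expressed through the relative entropy.

### 1.1. Related Literature

Van den Berg, Bolthausen and den Hollander [2] found the cost for the Wiener sausage to be smaller than typical by a constant factor. Their proof passes through a large deviation principle on a torus, and Phetpradap [19] adapted it to random walk. In our setting this concerns an excess of order $n^3$, which costs $e^{-\Theta(n)}$. A deficit has infinite rate at that speed. Related results for local functionals are due to Sznitman [22] and to Chiarini and Nitzschner [7].

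On $\mathbb Z^d$, Hamana and Kesten [15] studied atypically large ranges, and Asselah and Schapira [1] studied moderate deviations in the transient case. Dubroff and Kahn [12] proved that covering any graph in linear time is exponentially unlikely. For the planar torus, Collin and Popov [8] point out that conservation of the total time makes the two directions of deviation behave differently. We know of no earlier determination of either tail in the range of Theorem 1.1, nor of the exponent $3$.

The term $\kappa^3/(12\pi)$, with $\kappa^2=\beta\lambda$, has the form of the Debye–Hückel correction for a Coulomb gas, for which see Kennedy [17]. Edwards [13] derived such a term non-rigorously for polymer solutions. Theorem 1.2 proves it for a long weakly self-repelling walk at positive density.

Several ideas are borrowed. Conditioning on a skeleton comes from [2], and the dyadic splitting of the range from Le Gall [18]. The Gaussian comparison is a form of Lindeberg's method [6]. The symmetrization in Lemma 2.1 is related to [9].

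### 1.2. Roadmap

Section 2 fixes notation and states estimates for bridges and relative entropy. Section 3 proves the coarse-graining inequality and sets up the Gaussian comparison. The auxiliary lemmas are proved in Section 4 and the theorems in Section 5. Section 6 lists open questions.

## 2. Preliminaries

### 2.1. Notations and Conventions

We write $\|f\|_q$ for the $\ell^q$ norm of a function on the torus, $\|Y\|_{L^q}$ for the norm of a random variable, and $|y|$ for the distance of $y$ from $0$. Frequencies $k$ range over $\frac{2\pi}{n}\mathbb Z^3\cap(-\pi,\pi]^3$, and $\hat f(k)=\sum_yf(y)e^{ik\cdot y}$.

The $s$-step distribution $P^s$ has Fourier transform $(1-\mu_k)^s$, where $\mu_k=\frac13\sum_i\sin^2(k_i/2)$. Thus $\mu_k\asymp|k|^2$, and $\mu_k\sim|k|^2/12$ as $k\to0$. We use the standard bounds
$$|P^s(y)-n^{-3}|\le Cs^{-3/2},\qquad \|P^s-P^s(\cdot-z)\|_1\le C|z|s^{-1/2},\tag{2.1}$$
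and the fact that $P^s(y)\asymp n^{-3}$ when $s\asymp n^2$.

Constants $c,C$ depend only on $u$ and $\ell$. Constants $c_\varepsilon,C_\varepsilon$ may also depend on a parameter $\varepsilon$, and $C'$ on all fixed parameters. The symbol $o(1)$ refers to $n\to\infty$ with the parameters fixed, and inequalities are asserted for large $n$.

It suffices to treat one walk. Indeed, cut from one walk $\ell$ pieces of duration $t$, separated by gaps of length $n^2$. Their joint law has a density between two positive constants with respect to that of $\ell$ independent walks. Filling the gaps, or changing the duration by $O(n^2)$, changes $V$ by $O(n^2)$. By [11, Lemma 1.1] the means also agree up to $O(n^2)$. None of these changes affects the theorems.

From now on $V$ counts the vertices missed by $X_0,\dots,X_{t-1}$. A *scale* is a power of two that is at most $n^2$, and we assume that every scale divides $t$. We write
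$$u=t/n^3,\qquad w=u/g,\qquad \rho=e^{-w},$$
so that $24u\rho/g^2\to\beta$.

### 2.2. Blocks and Bridges

Given a scale $m$, split time into the blocks $[jm,(j+1)m)$ and let $\mathcal F_m=\sigma(X_{jm}:0\le j\le t/m)$. Given $\mathcal F_m$, the blocks are independent bridges. Let $R_j$ and $L_j$ be the range and the local time of block $j$, and put
$$p_j(y)=\mathbb P(y\in R_j\mid\mathcal F_m),\qquad \Lambda_j(y)=\mathbb E[L_j(y)\mid\mathcal F_m].$$
Then $0\le p_j\le\min(1,\Lambda_j)$ and $\|\Lambda_j\|_1=m$.

These are examples of *block functionals*, meaning families $f_j(y)=f(\omega_j,y-X_{jm})$, where $\omega_j$ lists the $m$ increments starting at time $jm$. When the index is dropped, we mean the first block of a walk started at $0$.

**Lemma 2.1.** *For every scale $m$ and every $q\ge2$, the following hold.*

(a) $\mathbb E|R|=m/g+O(\sqrt m)$ *and* $\operatorname{Var}|R|\le Cm^{3/2}$.

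(b) $\|\hat\Lambda(k)\|_{L^q}\le Cq\min(m,\mu_k^{-1})$. *Also* $\bigl\|\|\Lambda\|_2\bigr\|_{L^q}\le Cq\,m^{1/4}$ *and* $\bigl\|\|\Lambda\|_3\bigr\|_{L^q}\le Cq\log^{2/3}(2m)$.

(c) $\mathbb E\|p-\Lambda/g\|_2^2\le Cm^{3/8}\log(2m)$.

(d) *If a block functional satisfies $0\le f\le\Lambda$, then* $\operatorname{Var}\sum_jf_j(y)\le Cm^{-1/2}$.

(e) $\mathbb E|\hat L(k)-\hat\Lambda(k)|^2\le2m^3\mu_k$. *For $k\ne0$ and a block of any length $m$,*
$$0\le 2m/\mu_k-\mathbb E|\hat L(k)|^2\le m+2\mu_k^{-2}.$$

Our main object is the *energy*
$$\mathcal E_m=\sum_yF(S_m(y)),\qquad S_m=\sum_jp_j,\qquad F(s)=e^{-s}-\rho+\rho(s-w).$$
On $[0,\infty)$ we have $|F'|\le1$, $0\le F''\le1$ and $F(s)\asymp\min\{(s-w)^2,|s-w|\}$. Parts (a) and (d) give
$$\mathbb E\,\mathcal E_m\le Cn^3m^{-1/2}.\tag{2.2}$$

### 2.3. Relative Entropy

For a law $Q$ on trajectories, let $H(Q)=\mathbb E_Q\log(dQ/d\mathbb P)$. We use the variational formula $\log\mathbb Ee^Y=\max_Q(\mathbb E_QY-H(Q))$ and the following consequence.

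**Lemma 2.2.** *Let $Y$ be a sum of $\mathbb P$-martingale differences bounded by $b$, with predictable quadratic variation $\langle Y\rangle$. Then*
$$|\mathbb E_QY|\le2\sqrt{H(Q)\,\mathbb E_Q\langle Y\rangle}+2bH(Q).$$
*In particular, if the $Y_j\in[0,b]$ are independent under $\mathbb P$, then*
$$\mathbb E_Q\sum_jY_j\le2\,\mathbb E\sum_jY_j+3bH(Q).\tag{2.3}$$

*Proof.* For $|\theta|\le1/b$ we have $\mathbb E\exp(\theta Y-\theta^2\langle Y\rangle)\le1$. Hence $\theta\,\mathbb E_QY\le H(Q)+\theta^2\mathbb E_Q\langle Y\rangle$, and we optimize over $\theta$. For (2.3), use $\operatorname{Var}Y_j\le b\,\mathbb EY_j$. ∎

## 3. Coarse graining

### 3.1. From the Vacant Set to the Energy

**Proposition 3.1.** *Let $H(Q)=hn^3$. For a scale $m$ put*
$$a_m=n^{-3}\mathbb E_Q\mathcal E_m+hm+m^{-1/2},\qquad b_m=hm+m^{-1}\log^2(2m).$$
*Then*
$$\bigl|(\mathbb E_QV-\mathbb EV)-(\mathbb E_Q\mathcal E_m-\mathbb E\mathcal E_m)\bigr|\le Cn^3\sqrt{a_mb_m}.\tag{3.1}$$
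*In particular, by (2.2),*
$$\mathbb E_QV-\mathbb EV\ge\tfrac12\mathbb E_Q\mathcal E_m-Cn^3(hm+m^{-1/2}).\tag{3.2}$$

*Proof.* Let $\mathcal M_m=\mathbb E[V\mid\mathcal F_m]=\sum_y\prod_j(1-p_j(y))$, so that $\mathcal M_1=V$. Let $\sigma_m(y)=\sum_jp_j(y)^2$.

*Step 1: a fixed scale.* Fix $y$, and write $S=S_m(y)$, $\sigma=\sigma_m(y)$ and $\tau=\sum_jp_j(y)^3$. We have $|(1-p)e^p-e^{-p^2/2}|\le Cp^3$ on $[0,1]$. Also $\sigma^2\le S\tau$ and $S(e^{-S}-\rho)^2\le CF(S)$. Therefore
$$\prod_j(1-p_j(y))=e^{-S}-\tfrac\rho2\sigma+O\bigl(\tau+\sqrt{\tau F(S)}\bigr).$$
Summing over $y$, and writing $\mathcal T=\sum_j\|p_j\|_3^3$, we get
$$\mathcal M_m=\rho(1+w)n^3+\mathcal E_m-\rho\sum_j\bigl(\|p_j\|_1+\tfrac12\|p_j\|_2^2\bigr)+O\bigl(\mathcal T+\sqrt{\mathcal T\mathcal E_m}\bigr).$$

For each $q=1,2,3$ the variables $\|p_j\|_q^q$ are i.i.d. with values in $[0,m]$. For $q=1,2$ their variance is at most $Cm^{3/2}$, by Lemma 2.1(a),(b). By Lemma 2.2, the $Q$-mean and the $\mathbb P$-mean of each of these two sums differ by at most $Cn^3(\sqrt{hm^{1/2}}+hm)$. By (2.3), $\mathbb E_Q\mathcal T\le Cn^3b_m$. Together with (2.2), this gives
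$$\bigl|(\mathbb E_Q\mathcal M_m-\mathbb EV)-(\mathbb E_Q\mathcal E_m-\mathbb E\mathcal E_m)\bigr|\le Cn^3\sqrt{a_mb_m}.\tag{3.3}$$
The cruder bound $|\prod_j(1-p_j(y))-e^{-S}|\le\sigma$ gives in the same way
$$\bigl|\mathbb E_Q\mathcal M_m-\rho n^3-\mathbb E_Q\mathcal E_m\bigr|\le Cn^3(hm+m^{-1/2}).\tag{3.4}$$

*Step 2: halving the scale.* We claim that for $m\ge2$,
$$|\mathbb E_Q(\mathcal M_{m/2}-\mathcal M_m)|\le Cn^3\sqrt{hm(a_m+a_{m/2})}.\tag{3.5}$$
Give the blocks i.i.d. uniform labels $\theta_j\in[0,1]$, independent of the path under both laws. Starting from $\mathcal F_m$ and the labels, reveal the midpoints of the blocks in order of increasing label. The conditional expectation of $V$ is a $\mathbb P$-martingale that runs from $\mathcal M_m$ to $\mathcal M_{m/2}$.

Let $q_j(y)=\mathbb P(y\in R_j\mid\mathcal F_{m/2})$. The increment at block $j$ is
$$-\sum_y\Pi_j(y)\bigl(q_j(y)-p_j(y)\bigr),\qquad \Pi_j=\prod_{i\ne j}(1-\tilde p_i),$$
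where $\tilde p_i=q_i$ if $\theta_i<\theta_j$ and $\tilde p_i=p_i$ otherwise. This increment is bounded by $m$. Write $\Pi_j=\rho+(\Pi_j-\rho)$ and apply the Cauchy–Schwarz inequality with $\|q_j\|_1\le m$. The conditional variance of the increment is then at most
$$2\operatorname{Var}(\|q_j\|_1\mid\mathcal F_m)+2m\sum_y(\Pi_j(y)-\rho)^2p_j(y).\tag{3.6}$$
The first terms are i.i.d., bounded by $2m^2$, and have mean at most $Cm^{3/2}$. By (2.3), their sum has $Q$-mean at most $Cn^3ma_m$.

For the second term, fix the path, the vertex $y$ and the label $\theta_j$. The $\tilde p_i$ are then independent. Their sum over $i\neq j$ has mean $\sum_{i\ne j}(\theta_jq_i+(1-\theta_j)p_i)$ and variance at most $\sum_i(p_i^2+q_i^2)$. Each $q_i$ equals $p'+p''-p'p''$, where $p',p''$ belong to the two halves of block $i$. Hence $|\sum_iq_i-S_{m/2}|\le\sigma_{m/2}$ and $\sum_iq_i^2\le2\sigma_{m/2}$. It follows that the average of $(\Pi_j-\rho)^2$ over the labels is at most
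$$C\min\bigl\{1,\ (S_m-w)^2+(S_{m/2}-w)^2+\sigma_m+\sigma_{m/2}\bigr\}.$$

Multiply this by $\sum_jp_j=S_m$, and treat the cases $S_m\ge w+1$ and $S_m<w+1$ separately. The product is at most $C(F(S_m)+F(S_{m/2})+\sigma_m+\sigma_{m/2})$. By (2.3), $\mathbb E_Q\sum_y\sigma_m(y)\le Cn^3a_m$. So the sum of (3.6) over $j$ has $Q$-mean at most $Cn^3m(a_m+a_{m/2})$, and Lemma 2.2 gives (3.5).

*Step 3: summing over scales.* Let $B=\max_{m'\le m}(m'/m)^{1/2}a_{m'}$. The bounds (3.5) are dominated by a geometric series, so
$$|\mathbb E_Q(\mathcal M_{m'}-\mathcal M_m)|\le Cn^3\sqrt{hmB}\qquad\text{for all scales }m'\le m.$$
Using (3.4) at the scales $m'$ and $m$, we obtain
$$a_{m'}\le a_m+C\bigl(hm+(m')^{-1/2}+\sqrt{hmB}\bigr).$$
Thus $B\le Ca_m+C\sqrt{hmB}$. Since $hm\le a_m$, this forces $B\le Ca_m$. Taking $m'=1$ gives $|\mathbb E_Q(V-\mathcal M_m)|\le Cn^3\sqrt{a_mb_m}$. With (3.3), this proves (3.1). ∎

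### 3.2. From the Energy to a Gaussian Field

Let $\lambda$ be as in Theorem 1.2, and put
$$\xi=\lambda^{-1/2},\qquad \mathcal N=n^3\xi^{-3},\qquad \kappa=1/50 .$$
Fix a small $\varepsilon>0$. Let $m$ and $M$ be the largest powers of two below $\varepsilon^2\xi^2$ and $\varepsilon^{-4}\xi^2$, respectively. Write $S=S_m$ and $\mathcal G=\mathcal F_M$.

For the $i$-th block at scale $M$, let $W_i$ be the sum of the $p_j$ over the blocks of scale $m$ inside it. Truncate it by setting
$$\widetilde W_i(y)=W_i(y)\,\mathbf 1\{\|W_i\|_3^3\le\xi^\kappa\}\,\mathbf 1\{|y-X_{iM}|\le\xi^{1+\kappa}\}.$$
Define
$$\widetilde S=\sum_i\widetilde W_i,\qquad T_i=\widetilde W_i-\mathbb E[\widetilde W_i\mid\mathcal G],\qquad \delta=\sum_iT_i,\qquad \delta^0=\widetilde S-w-\delta .$$
The field $\delta^0$ is $\mathcal G$-measurable. Given $\mathcal G$, the $T_i$ are independent and centered, and they satisfy
$$\|T_i\|_1\le C_\varepsilon\xi^2,\qquad \|T_i\|_2^2\le C_\varepsilon\xi^{1+\kappa/2},\qquad \|T_i\|_3^3\le8\xi^\kappa.\tag{3.7}$$

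Let $\Sigma(y,y')=\mathbb E[\delta(y)\delta(y')\mid\mathcal G]$ and $\bar\Sigma(z)=\mathbb E\Sigma(y,y+z)$. Let $s(k)\ge0$ be the Fourier transform of $\bar\Sigma$. With $\psi(v)=\frac12(v-\log(1+v))$, put
$$\Psi(\alpha)=\sum_k\psi(\alpha\lambda\rho\,s(k)),\qquad \mathcal W=\tfrac12\lambda\rho\,n^3\bar\Sigma(0).$$

**Lemma 3.2.** *We have*
$$\mathbb E\|W-\widetilde W\|_1\le C_\varepsilon\xi^{-10},\qquad \mathbb E\,\delta^0(y)^2\le C\varepsilon^2/\xi,\qquad \bar\Sigma(0)\le C/(\varepsilon\xi).$$
*For $\alpha\in\{1,2\}$,*
$$\lim_{\varepsilon\to0}\limsup_{n\to\infty}\Bigl|\frac{\Psi(\alpha)}{\mathcal N}-\frac{(\alpha\beta)^{3/2}}{12\pi}\Bigr|=0 .$$

Call a sequence of laws $Q$ *admissible* if $H(Q)\le C_\varepsilon\mathcal N$ and $\mathbb E_Q\mathcal E_m\le C_\varepsilon n^3/\xi$. By (2.2), $\mathbb P$ is admissible. For admissible $Q$, Lemma 3.2 and (2.3) give
$$\mathbb E_Q\|S-\widetilde S\|_1\le C_\varepsilon n^3/\xi.\tag{3.8}$$

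**Lemma 3.3.** *If $Q$ is admissible, then for every $z$,*
$$\mathbb E_Q\sum_y|\Sigma(y,y+z)-\bar\Sigma(z)|\le C_\varepsilon n^3\xi^{-10/9+2\kappa}.$$

Next we replace $F$ by a function with a small Lipschitz constant. Fix a smooth even function $\chi$, nonincreasing in $|v|$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. For $A\ge1$, define $\phi_A$ by $\phi_A(0)=\phi_A'(0)=0$ and $\phi_A''=\chi(\cdot/A)$. Let $\phi_\infty(v)=v^2/2$. Put
$$\Phi_A(f)=\rho\,\xi^{-3}\sum_y\phi_A\bigl(\sqrt\xi\,f(y)\bigr),\qquad Z_A(\alpha)=\mathbb E\bigl[e^{-\alpha\Phi_A(\delta)}\mid\mathcal G\bigr].$$

**Lemma 3.4.** *Let $Q$ be admissible and $\alpha\in\{1,2\}$. With $\eta_A=C_\varepsilon e^{-c_\varepsilon A^2}$,*
$$\mathbb E_Q\bigl|\log Z_A(\alpha)-\Psi(\alpha)+\alpha\mathcal W\bigr|\le(\eta_A+o(1))\mathcal N,\tag{3.9}$$
$$\mathbb E_Q\log\mathbb E\bigl[e^{-\Phi_A(\widetilde S-w)}\mid\mathcal G\bigr]\le\Psi(1)-\mathcal W+(\eta_A+o(1))\mathcal N.\tag{3.10}$$

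The lower bound in Theorem 1.2 uses the law $Q_A$ with density $e^{-\Phi_A(\delta)}/Z_A(1)$.

**Lemma 3.5.** *We have $|\lambda\mathbb E\mathcal E_m-\mathcal W|\le C\sqrt\varepsilon\,\mathcal N$. If $A$ is large enough in terms of $\varepsilon$, then $H(Q_A)\le C\mathcal N$ and*
$$\lambda\mathbb E_{Q_A}\mathcal E_m\le\mathbb E_{Q_A}\Phi_A(\delta)+C\sqrt\varepsilon\,\mathcal N\le C\mathcal N/\varepsilon.$$

## 4. Proofs of Auxiliary Results

### 4.1. Proof of Lemma 2.1

(a) On $\mathbb Z^3$, the probability of no return within $s$ steps is $1/g+O((s+1)^{-1/2})$. The same holds on the torus for $s\le n^2$, because the lifted walk visits $n\mathbb Z^3\setminus\{0\}$ by time $n^2$ with probability $O(1/n)$. Counting last visits gives the mean.

The ranges $R',R''$ of the two halves of the block have independent sizes, and $|R|=|R'|+|R''|-|R'\cap R''|$. By the formula for the mean, $\mathbb E|R'\cap R''|=O(\sqrt m)$. Hence $\mathbb E|R'\cap R''|^2\le Cm^{3/2}$. The standard deviations $d_m$ of $|R|$ therefore satisfy $d_m\le\sqrt2\,d_{m/2}+Cm^{3/4}$, which gives $d_m\le Cm^{3/4}$.

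(b) Let $X'$ be obtained by permuting the $m$ increments uniformly at random. The endpoint $X_m$ is a symmetric function of the increments, so
$$\mathbb E\bigl|\mathbb E[e^{ik\cdot X_s}\mid X_m]\bigr|^2\le\mathbb E\,e^{ik\cdot(X_s-X_s')}=\mathbb E(1-\mu_k)^{2J}.$$
Here $J$ counts the elements of a uniform $s$-subset of $\{1,\dots,m\}$ that exceed $s$. Means of convex functions are smaller under sampling without replacement than with replacement [16, Theorem 4]. So the right side is at most $\exp(-\mu_ks(m-s)/m)$.

The conditional expectation is bounded by $1$. Its $L^q$ norm is therefore at most $\exp(-\mu_ks(m-s)/(qm))$, and summing over $s<m$ gives the first bound. The other two follow from the Plancherel, Hausdorff–Young and Minkowski inequalities, since
$$n^{-3}\sum_k\min(m,\mu_k^{-1})^2\le C\sqrt m,\qquad n^{-3}\sum_k\min(m,\mu_k^{-1})^{3/2}\le C\log(2m).$$

(c) Let $I_s$ indicate that the walk does not return to $X_s$ during $(s,m)$. Then
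$$p(y)-\Lambda(y)/g=\sum_{s<m}\mathbb E\bigl[\mathbf 1\{X_s=y\}(I_s-1/g)\mid X_m\bigr].$$
Let $r=\lceil\sqrt m\,\rceil$. For $s<m-r$, let $I_s'$ indicate that there is no return within $r$ steps. Replacing $I_s-1/g$ by $I_s'-\mathbb EI_s'$ changes the $s$-th term by $O(r^{-1/2})$ in expected $\ell^1$ norm.

By exchangeability, $\mathbb E[I_s'\mid X_s,X_m]$ equals the conditional expectation of an average of $\lfloor(m-s)/r\rfloor$ independent copies of $I_s'$. Its standard deviation is thus at most $C\sqrt{r/(m-s)}$. Altogether,
$$\mathbb E\|p-\Lambda/g\|_1\le C\bigl(r+mr^{-1/2}+\sqrt{rm}\bigr)\le Cm^{3/4}.$$
Now use $\|f\|_2^2\le\|f\|_1^{1/2}\|f\|_3^{3/2}$ and (b).

(d) If $|i-j|\le1$, the covariance of $f_i(y)$ and $f_j(y)$ is at most $n^{-3}\mathbb E\|\Lambda\|_2^2\le Cn^{-3}\sqrt m$. If $j-i=r+1\ge2$, condition on the path up to time $(i+1)m$ and use (2.1). This bounds the covariance by $Cmn^{-3}\cdot m(rm)^{-3/2}$. Summing over $i$ and $j$ gives the claim.

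(e) We have $\mathbb E|\hat L-\hat\Lambda|^2\le\mathbb E|\hat L-m|^2$, and $\mathbb E|e^{ik\cdot X_s}-1|^2\le2m\mu_k$ for $s<m$. The second claim follows by summing $\mathbb E|\hat L(k)|^2=\sum_{s,s'<m}(1-\mu_k)^{|s-s'|}$. ∎

### 4.2. Proof of Lemma 3.2

By Lemma 2.1(b), every $L^q$ norm of $\|W\|_3$ is at most $C_\varepsilon q\log\xi$. By Azuma's inequality, a block leaves the ball of radius $\xi^{1+\kappa}$ with probability smaller than any power of $1/\xi$. This proves the first bound.

The variance of $\delta^0(y)$ is at most $CM^{-1/2}$, by Lemma 2.1(d) at scale $M$. Its mean is $O(m^{-1/2})$. This proves the second bound.

Let $L$ be the local time of a block at scale $M$, and put $T^*=g^{-1}(\mathbb E[L\mid\mathcal F_m]-\mathbb E[L\mid\mathcal F_M])$. Then
$$s(k)=\frac uM\,\mathbb E|\hat T(k)|^2,\qquad\text{and we define}\qquad s^*(k)=\frac uM\,\mathbb E|\hat T^*(k)|^2.$$
The ratio $M/m$ is bounded in $n$. Lemma 2.1(b),(c) and the first bound therefore give $\mathbb E\|T-T^*\|_2^2=o(\xi)$ and $\mathbb E\|T\|_2^2\le C_\varepsilon\xi$. By the Cauchy–Schwarz inequality,
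$$\sum_k|s(k)-s^*(k)|=o(n^3/\xi).\tag{4.1}$$
Moreover, $n^{-3}\sum_ks^*(k)$ is the variance of $\sum_iT_i^*(y)$. This is at most $g^{-2}\operatorname{Var}\sum_j\Lambda_j(y)\le Cm^{-1/2}$, where the $\Lambda_j$ are taken at scale $m$. The bound on $\bar\Sigma(0)$ follows.

By orthogonality,
$$g^2\,\mathbb E|\hat T^*|^2=\mathbb E|\hat L|^2-\mathbb E\bigl|\mathbb E[\hat L\mid\mathcal F_M]\bigr|^2-\mathbb E\bigl|\hat L-\mathbb E[\hat L\mid\mathcal F_m]\bigr|^2 .$$
Thus $s^*(0)=0$. For $k\ne0$, Lemma 2.1(b),(e) give
$$s^*(k)\le\frac{2u}{g^2\mu_k},\qquad s^*(k)=\frac{2u}{g^2\mu_k}\Bigl(1+O\bigl(\mu_k+(M\mu_k)^{-1}+m^2\mu_k^2\bigr)\Bigr).$$
Since $\psi$ is Lipschitz, (4.1) lets us replace $s$ by $s^*$ in $\Psi$ at a cost $o(\mathcal N)$.

Put $\zeta=\xi k$. As $\psi(v)\le\min(v,v^2)$, the frequencies with $|\zeta|\notin[\theta,1/\theta]$ contribute at most $C\theta\mathcal N$. On the remaining frequencies, $\lambda\rho s^*(k)$ tends uniformly to $\beta/|\zeta|^2$ as $n\to\infty$ and then $\varepsilon\to0$. The mesh $2\pi\xi/n$ tends to zero, so $\Psi(\alpha)/\mathcal N$ converges to $I(\alpha\beta)$, where
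$$I(b)=\int_{\mathbb R^3}\psi(b/|\zeta|^2)\,\frac{d\zeta}{(2\pi)^3}.$$
Finally, $I'(b)=\frac{b}{4\pi^2}\int_0^\infty\frac{dr}{r^2+b}=\frac{\sqrt b}{8\pi}$, so $I(b)=b^{3/2}/(12\pi)$. ∎

### 4.3. Proof of Lemma 3.3

Let $N=t/M$ be the number of blocks, and let $\nu=\sum_{i<N}\mathbf 1_{\{X_{iM}\}}$. Consider a block functional $f$ at scale $M$ that always satisfies $\|f\|_1\le b$ and $\|f\|_{3/2}\le b\xi^{-1+\kappa}$. Put $\bar f=\mathbb Ef$. We first show that
$$\mathbb E_Q\Bigl\|\sum_if_i-\bar f*\nu\Bigr\|_1\le C_\varepsilon Nb\,\xi^{-1/3+\kappa}.\tag{4.2}$$

Split the sum into a $Q$-martingale and a predictable part. The $i$-th predictable term has $\ell^1$ norm at most $2b$ times the total variation distance between the conditional laws of $\omega_i$ under $Q$ and under $\mathbb P$. By Pinsker's inequality and the chain rule, these terms contribute at most $Cb\sqrt{NH(Q)}\le C_\varepsilon Nb\,\xi^{-1/2}$.

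Martingale differences satisfy $\mathbb E|\sum_iD_i|^{3/2}\le2\sum_i\mathbb E|D_i|^{3/2}$ by [3]. Also $\|\cdot\|_1\le n\|\cdot\|_{3/2}$ on the torus. So the martingale contributes at most $CnN^{2/3}b\,\xi^{-1+\kappa}$. Since $nN^{-1/3}\le C_\varepsilon\xi^{2/3}$, this proves (4.2).

Apply (4.2) to the block functional $\bar f(\cdot-X_{(i+1)M})$. Its sum differs from $\bar f*\nu$ by two boundary terms, of total norm at most $2b\le C_\varepsilon Nb/\xi$. Hence $\mathbb E_Q\|\bar f*\nu-\bar f*P^M*\nu\|_1$ also obeys the bound in (4.2). Convolution with $P^M$ contracts $\ell^1$, so we may iterate this $r=\lceil\xi^{2/9}\rceil$ times.

Suppose in addition that $f$ vanishes outside the ball of radius $\xi^{1+\kappa}$. By (2.1), $\bar f*P^{rM}$ is within $Cb\,\xi^\kappa r^{-1/2}$ of $(\sum_y\bar f(y))P^{rM}$ in $\ell^1$. With $\nu'=P^{rM}*\nu$, we obtain
$$\mathbb E_Q\Bigl\|\sum_if_i-\Bigl(\sum_y\bar f(y)\Bigr)\nu'\Bigr\|_1\le C_\varepsilon Nb\,\xi^{-1/9+\kappa}.\tag{4.3}$$

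We use (4.3) twice. First take $f=\widetilde W$ and $b=M$. The hypothesis holds because $\|f\|_{3/2}^2\le\|f\|_1\|f\|_3$. Here $\sum_y\bar f(y)$ is within $C_\varepsilon\xi$ of $M/g$. Admissibility, (3.8) and the bound $|s-w|\le C(\sqrt{F(s)}+F(s))$ give $\mathbb E_Q\|\widetilde S-w\|_1\le C_\varepsilon n^3\xi^{-1/2}$. Hence
$$\mathbb E_Q\|\nu'-u/M\|_1\le C_\varepsilon N\xi^{-1/9+\kappa}.$$

Next take $f(y)=\mathbb E[T(y)T(y+z)\mid\mathcal G]$. By (3.7) we may choose $b=C_\varepsilon\xi^{1+\kappa}$. For this functional, $\sum_if_i(y)=\Sigma(y,y+z)$ and $(u/M)\sum_y\bar f(y)=\bar\Sigma(z)$. The lemma follows from (4.3) and the last display. ∎

### 4.4. Proof of Lemma 3.4

Let $\Gamma$ be an independent centered stationary Gaussian field with covariance $\bar\Sigma$. Condition on $\mathcal G$, and let $f$ be either $0$ or $\delta^0$. Put
$$U=e^{-\alpha\Phi_A},\qquad Y_\theta=f+\sqrt\theta\,\delta+\sqrt{1-\theta}\,\Gamma,\qquad Z(\theta)=\mathbb EU(Y_\theta).$$

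The mixed partial derivatives of $\Phi_A$ vanish. Its pure partial derivatives of orders $1,2,3$ are bounded by $C'\xi^{-5/2}$, $C'\xi^{-2}$ and $C'\xi^{-3/2}$. Hence
$$|\partial_y\partial_{y'}U|\le C'U\bigl(\xi^{-5}+\xi^{-2}\mathbf 1_{y=y'}\bigr).$$
Along directions satisfying (3.7), the third derivatives of $U$ are at most $C'\xi^{-3/2+\kappa}U$. A shift in such a direction changes $U$ by a bounded factor.

Gaussian integration by parts gives
$$Z'(\theta)=\frac1{2\sqrt\theta}\sum_i\mathbb E\,DU(Y_\theta)[T_i]-\frac12\sum_{y,y'}\bar\Sigma(y'-y)\,\mathbb E\,\partial_y\partial_{y'}U(Y_\theta).$$
Expand the $i$-th term around $Y_\theta-\sqrt\theta\,T_i$, which is independent of $T_i$. The zeroth-order term has mean zero. In the first-order term, replace $T_i$ by an independent copy $T_i'$ and move the base point back to $Y_\theta$. This gives
$$\bigl|\theta^{-1/2}\mathbb E\,DU(Y_\theta)[T_i]-\mathbb E\,D^2U(Y_\theta)[T_i',T_i']\bigr|\le C'\xi^{-3/2+\kappa}Z(\theta).$$
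Summing over $i$ and integrating $Z'/Z$, we find
$$\Bigl|\log\frac{Z(1)}{Z(0)}\Bigr|\le C'n^3\xi^{-7/2+\kappa}+C'\sum_{y,z}\bigl(\xi^{-5}+\xi^{-2}\mathbf 1_{z=0}\bigr)|\Sigma(y,y+z)-\bar\Sigma(z)|.$$
Only the $O(\xi^{3+3\kappa})$ values of $z$ with $|z|\le2\xi^{1+\kappa}$ contribute. Since $5\kappa<1/9$, Lemma 3.3 shows that the right side has $Q$-mean $o(\mathcal N)$.

It remains to estimate $Z(0)$. The function $U$ is even and log-concave. By Prékopa's theorem [21], which says that marginals of log-concave functions are log-concave, so is $f\mapsto\mathbb EU(f+\Gamma)$. Hence $\mathbb EU(\delta^0+\Gamma)\le\mathbb EU(\Gamma)$.

For the same reason, $\mathbb E[U(\Gamma)\mid\Gamma(y)=v]$ is nonincreasing in $|v|$. The function $\phi_\infty-\phi_A$ is nondecreasing in $|v|$ and vanishes on $[-A,A]$. So tilting by $U$ decreases the mean of $(\Phi_\infty-\Phi_A)(\Gamma)$. By Jensen's inequality and the bound $\xi\bar\Sigma(0)\le C/\varepsilon$,
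$$0\le\log\mathbb EU(\Gamma)-\log\mathbb Ee^{-\alpha\Phi_\infty(\Gamma)}\le\alpha\,\mathbb E(\Phi_\infty-\Phi_A)(\Gamma)\le\eta_A\mathcal N.$$
Finally,
$$\log\mathbb Ee^{-\alpha\Phi_\infty(\Gamma)}=-\frac12\sum_k\log(1+\alpha\lambda\rho s(k))=\Psi(\alpha)-\alpha\mathcal W .$$
Both assertions follow. ∎

### 4.5. Proof of Lemma 3.5

Let $Q$ be either $\mathbb P$ or $Q_A$. Both are translation invariant, and they agree on $\mathcal G$. Fix $y$ and put $Y=\sqrt\xi\,\delta(y)$.

Resampling one block changes $\Phi_A(\delta)$ by at most $\vartheta=C_\varepsilon A\xi^{-1/2}$. Given $\mathcal G$ and the earlier blocks, the $Q$-law of block $i$ therefore has density in $[e^{-\vartheta},e^\vartheta]$ with respect to its $\mathbb P$-law. So $\delta(y)$ is the sum of a predictable part, bounded by $C\vartheta(w+\delta^0(y))$, and a $Q$-martingale.

Given $\mathcal G$, this martingale has second moment at most $2\Sigma(y,y)$. By the Burkholder–Rosenthal inequality [5], its third absolute moment is at most $C(\Sigma(y,y)^{3/2}+\gamma)$. Here $\gamma=\sum_i\mathbb E[|T_i(y)|^3\mid\mathcal G]$ has mean at most $C\xi^{-2+\kappa}$.

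Let $\mathcal B$ be the event that $|\Sigma(y,y)-\bar\Sigma(0)|>1/\xi$ or $|\delta^0(y)|>1$. By Lemmas 3.2 and 3.3, $\delta^0(y)\to0$ in $L^2$ and $\xi(\Sigma(y,y)-\bar\Sigma(0))\to0$ in $L^1$. Hence
$$\mathbb E_Q[Y^2;\mathcal B]=o(1),\qquad \mathbb E_Q[|Y|^3;\mathcal B^c]\le C_\varepsilon A^3.\tag{4.4}$$

Now let $Q=Q_A$. Jensen's inequality and (3.9), the latter applied to $\mathbb P$, give
$$\mathbb E_Q(\Phi_A-\Phi_{A/4})(\delta)\le\mathbb E\log\frac{Z_{A/4}(1)}{Z_A(1)}\le(2\eta_{A/4}+o(1))\mathcal N .$$
The difference $\phi_A-\phi_{A/4}$ is nonnegative, and it is at least $A^2/8$ outside $[-A,A]$. Thus $Q(|Y|>A)\le C\eta_{A/4}+o(1)$. By (4.4) and Hölder's inequality, $\mathbb E_Q[Y^2;|Y|>A]\le\sqrt\varepsilon$ for large $A$. Tilting by $e^{-\Phi_A}$ decreases the mean of $\Phi_A$, so
$$\tfrac12\lambda\rho\,\mathbb E_Q\|\delta\|_2^2\le\mathbb E_Q\Phi_A(\delta)+\sqrt\varepsilon\,\mathcal N\le\mathcal W+\sqrt\varepsilon\,\mathcal N\le C\mathcal N/\varepsilon.\tag{4.5}$$
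Under $\mathbb P$, the left side of (4.5) equals $\mathcal W$.

For both laws, the density bound gives $\mathbb E_Q\|S-\widetilde S\|_1\le2\mathbb E\|S-\widetilde S\|_1=o(n^3/\xi)$. So we may replace $S$ by $\widetilde S=w+\delta^0+\delta$ in $\mathcal E_m$. Pointwise,
$$\bigl|F(\widetilde S)-\tfrac\rho2\delta^2\bigr|\le C\bigl(|\delta^0\delta|+(\delta^0)^2+\min\{\delta^2,|\delta|^3\}\bigr).$$
The last term has $Q$-mean $o(1/\xi)$, by (4.4). The other two have $Q$-mean at most $C\sqrt\varepsilon/\xi$, by Lemma 3.2 and (4.5). This proves both claims about $\mathcal E_m$.

Finally, by Jensen's inequality and (3.9),
$$H(Q_A)\le\mathbb E\log\frac{Z_A(2)}{Z_A(1)^2}\le\Psi(2)+(3\eta_A+o(1))\mathcal N\le C\mathcal N.\qquad∎$$

## 5. Proofs of Main Results

### 5.1. Proof of Theorem 1.2

*Upper bound.* Let $Q$ have density proportional to $e^{-\lambda V}$. Then
$$0\le\log\mathbb Ee^{-\lambda(V-\mathbb EV)}=-\lambda(\mathbb E_QV-\mathbb EV)-H(Q).\tag{5.1}$$
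Apply (3.2) at a scale comparable to a small constant times $\xi^2$. With (5.1), this gives $H(Q)\le\frac12H(Q)+C\mathcal N$, so $H(Q)\le C\mathcal N$.

By (5.1), $\mathbb E_QV\le\mathbb EV$. So (3.2) at the scale $m$ of Section 3.2 gives $\mathbb E_Q\mathcal E_m\le Cn^3/(\varepsilon\xi)$. Thus $Q$ is admissible, with $a_m\le C/(\varepsilon\xi)$ and $b_m\le C\varepsilon^2/\xi$. By (3.1) and Lemma 3.5,
$$\log\mathbb Ee^{-\lambda(V-\mathbb EV)}\le\mathcal W-\lambda\mathbb E_Q\mathcal E_m-H(Q)+C\sqrt\varepsilon\,\mathcal N.$$

Comparing second derivatives shows that $\lambda\mathcal E_m\ge e^{-2A/\sqrt\xi}\,\Phi_A(S-w)$. By (3.8) and the Lipschitz bound on $\Phi_A$, it follows that
$$\lambda\mathbb E_Q\mathcal E_m\ge\mathbb E_Q\Phi_A(\widetilde S-w)-o(\mathcal N).$$
The variational formula, applied conditionally on $\mathcal G$, gives
$$-\mathbb E_Q\Phi_A(\widetilde S-w)-H(Q)\le\mathbb E_Q\log\mathbb E\bigl[e^{-\Phi_A(\widetilde S-w)}\mid\mathcal G\bigr].$$
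By (3.10), for large $A$ we obtain
$$\log\mathbb Ee^{-\lambda(V-\mathbb EV)}\le\Psi(1)+C\sqrt\varepsilon\,\mathcal N.$$

*Lower bound.* Take $Q=Q_A$ with $A$ large. By Lemma 3.5, the same bounds on $a_m$ and $b_m$ hold. The variational formula, (3.1), Lemma 3.5 and (3.9) give
$$\begin{aligned}\log\mathbb Ee^{-\lambda(V-\mathbb EV)}&\ge\mathcal W-\mathbb E_Q\Phi_A(\delta)-H(Q)-C\sqrt\varepsilon\,\mathcal N\\&=\mathcal W+\mathbb E\log Z_A(1)-C\sqrt\varepsilon\,\mathcal N\ \ge\ \Psi(1)-C\sqrt\varepsilon\,\mathcal N.\end{aligned}$$
Let $n\to\infty$ and then $\varepsilon\to0$. Lemma 3.2 completes the proof. ∎

### 5.2. Proof of Theorem 1.1

*The deficit.* Put $s_n=x^3/n^6$ and $Y_n=(\mathbb EV-V)/x$. For $\theta>0$, Theorem 1.2 with $\lambda=\theta x^2/n^6$ gives
$$s_n^{-1}\log\mathbb Ee^{\theta s_nY_n}\to(\beta\theta)^{3/2}/(12\pi).$$
The limit is differentiable, and its derivative maps $(0,\infty)$ onto $(0,\infty)$. Chernoff's bound and the usual tilting argument [10, Section 2.3] give
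$$-s_n^{-1}\log\mathbb P(Y_n\ge1)\to\sup_{\theta>0}\Bigl(\theta-\frac{(\beta\theta)^{3/2}}{12\pi}\Bigr)=\frac{64\pi^2}{3\beta^3}.$$
This is (1.1).

*The excess.* Now put $s_n=x/n^2$, and let $m$ be the largest power of two below $\varepsilon^2n^2$. There are $N=t/m\le C_\varepsilon n$ blocks.

*Step 1: reduction to the energy.* Given $K\ge1$ and $\theta>0$, we claim that for small $\varepsilon$,
$$\mathbb P\bigl(|V-\mathbb EV-\mathcal E_m|>\theta x,\ \mathcal E_m\le Kx\bigr)\le e^{-Ks_n}.\tag{5.2}$$
If not, then along a subsequence one of the two signs has probability at least $\frac12e^{-Ks_n}$. Let $Q$ be the law conditioned on that event. Then $H(Q)\le2Ks_n$, so $a_m\le CKx/n^3$ and $b_m\le CK\varepsilon^2x/n^3$. Also $\mathbb E\mathcal E_m=o(x)$. Now (3.1) gives $\theta x\le CK\varepsilon x+o(x)$, which is false for small $\varepsilon$.

*Step 2: high frequencies.* Let $\Pi_J$ be the projection onto the frequencies $0<|k|\le2\pi J/n$. Write
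$$S_m-w=Y+Y',\qquad Y=g^{-1}\Pi_J\sum_j\Lambda_j,\qquad Y'=\sum_jf_j,$$
where $f=p-g^{-1}\Pi_J\Lambda-m/(gn^3)$. By Lemma 2.1(b),(c), we have $\mathbb E\|f\|_2^2\le Cn/J$ and $\bigl\|\|f\|_2\bigr\|_{L^q}\le Cq\sqrt n$.

Let $\bar f_0$ be $\mathbb Ef$ minus its spatial average, and put $\varphi=\sum_{r\ge0}P^{rm}*\bar f_0$. Then $\|\varphi\|_2\le C_\varepsilon\|\mathbb Ef\|_2$. The block functional
$$D=f-\mathbb Ef+\varphi(\cdot-X_m)-P^m*\varphi$$
is centered. The difference $Y'-\sum_jD_j$ consists of two translates of $\pm\varphi$ and the constant $N(\mathbb E|R|-m/g)/n^3$. Its $\ell^2$ norm is therefore at most $C_\varepsilon\sqrt n$.

By the Cauchy–Schwarz inequality, for all integers $q\ge2$,
$$N\,\mathbb E\|D\|_2^q\le\tfrac12q!\,B^2b^{q-2},\qquad B^2=C_\varepsilon n^2J^{-1/2},\quad b=C_\varepsilon\sqrt n .$$
Under this condition, Bernstein's inequality for Hilbert space martingales [20, Theorem 3.3] bounds $\mathbb P(\|\sum_jD_j\|_2\ge r)$ by $2\exp(-r^2/(2B^2+2br))$. Since $b\sqrt x=o(n^2)$, for any $K,\theta'>0$ we can choose $J$ such that
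$$\mathbb P(\|Y'\|_2^2>\theta'x)\le e^{-Ks_n}.\tag{5.3}$$

*Step 3: low frequencies.* The field $Y$ lies in a space whose dimension does not depend on $n$. Its covariance is translation invariant. By Lemma 2.1(e), its eigenvalue at $k$ is at most $2u/(g^2\mu_k)$. At the lowest frequency the eigenvalue equals this bound up to a factor $1+O(\varepsilon^4)+o(1)$. So the largest eigenvalue is
$$c_*=(1+O(\varepsilon^4)+o(1))\,\frac{6un^2}{\pi^2g^2}.$$

The stationary chain $(X_{jm},X_{(j+1)m})_j$ has a two-step kernel that dominates $c_\varepsilon$ times its invariant law. For such a chain and a centered function bounded by a small number $b'$, the sum $\mathsf S$ of $N$ consecutive values satisfies
$$\log\mathbb Ee^{\mathsf S}=\tfrac12\operatorname{Var}\mathsf S+O_\varepsilon(Nb'^3).$$
This is the standard consequence of analytic perturbation of the leading eigenvalue [14].

Apply it to $\mathsf S=\langle v,Y\rangle$ with $\|v\|_2\le C'\sqrt x/n^2$. Then $b'\le C'\sqrt{x/n^3}$, so the error is $o(s_n)$. The Gärtner–Ellis theorem, applied along subsequences on which the rescaled eigenvalues converge, gives for fixed $r>0$
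$$\log\mathbb P\bigl(\tfrac\rho2\|Y\|_2^2\ge rx\bigr)\sim-\frac{rx}{\rho c_*}=-(1+O(\varepsilon^4)+o(1))\frac{4\pi^2}{\beta}\,rs_n.\tag{5.4}$$

*Step 4: conclusion.* Suppose that $\|Y\|_2^2\le Kx$ and $\|Y'\|_2^2\le\theta'x$, with $\theta'\le1$. Then $\|Y\|_\infty\le C'\sqrt{x/n^3}\to0$. Since $0\le F''\le1$,
$$\bigl|\mathcal E_m-\tfrac\rho2\|Y\|_2^2\bigr|\le C\sqrt{K\theta'}\,x+o(x).$$
In (5.3) we may take $K$ arbitrarily large and then $\theta'$ arbitrarily small. So (5.4) also holds with $\mathcal E_m$ in place of $\frac\rho2\|Y\|_2^2$. By (5.2),
$$\mathbb P\bigl((1+\theta)x\le\mathcal E_m\le Kx\bigr)-e^{-Ks_n}\le\mathbb P(V\ge\mathbb EV+x)\le\mathbb P\bigl(\mathcal E_m\ge(1-\theta)x\bigr)+e^{-Ks_n}.$$
Fix a large $K$. Letting $n\to\infty$, then $\varepsilon\to0$, and then $\theta\to0$ proves (1.2). ∎

### 5.3. Proof of Theorem 1.3

We may assume that the event $\{V\le\mathbb EV-x\}$ has positive probability, which we write as $e^{-hn^3}$. Let $Q$ be the law conditioned on it, so that $H(Q)=hn^3$. If $h>1$ the bound is trivial, since $x\le n^3$.

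Otherwise apply (3.2) at the largest scale not exceeding $h^{-2/3}$. This gives $x\le C(n^3h^{1/3}+n^2)$. Hence $hn^3\ge cx^3/n^6$ whenever $x\ge2Cn^2$. Smaller values of $x$ are absorbed in the prefactor.

If the second assertion failed, there would be counterexamples $\theta_j\to0$ and $n_j\to\infty$ with $\theta_jn_j\to\infty$. This contradicts (1.1) with $x=\theta_jn_j^3$. ∎

## 6. Discussion and Further Questions

1. Our proofs cover only dimension three. The heuristic of Remark 1.4 suggests that the logarithm of the probability of a deficit $x$ has order $-x^2/(n^4\log(n^4/x))$ when $d=4$, and order $-x^2/n^d$ when $d\ge5$. The Cauchy–Schwarz step in (3.6) is too wasteful to give these orders.

2. We have not shown that $n^{-3}\log\mathbb P(V\le\mathbb EV-\theta n^3)$ converges for fixed $\theta$. Theorem 1.3 shows that every subsequential limit vanishes to exactly third order at $\theta=0$.

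3. The law $Q_A$ suggests what the walk looks like when it is conditioned on a deficit $x$. Its local time should resemble a massive Gaussian free field with correlation length $\beta n^3/(8\pi x)$. It would be interesting to prove this convergence.

4. For the intersection of ranges studied in [11], the function that replaces $F$ is not convex in general. What are the two tails in that case?
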